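\documentclass[11pt]{article}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hull}{Hull}

\begin{document}

\title{Discrete uniformly distributed measures are crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how much symmetry a discrete subset of $\RR^n$ must have if each of its points sees the same distances, with the same multiplicities. Kirchheim and Preiss \cite{KiP} answered this on the line and for bounded sets in the plane. The unbounded case has remained open even in the plane, where a recent example \cite{PTS} shows that the set need not be homogeneous. We prove, in every dimension, that the symmetry group of such a set has finitely many orbits, so that the set is periodic under a lattice of screw motions. More generally, a locally finite set has finitely many orbits if and only if its points have finitely many distance distributions.
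\end{abstract}

\vspace{10pt}

\noindent AMS Subject Classification: 28A75, 28C15, 52C23

\section{Introduction}

A Radon measure on $\RR^n$ is uniformly distributed if the mass of a ball centered in its support depends only on the radius. These measures are the model objects in the work of Preiss on densities \cite{Pre}, and Kirchheim and Preiss \cite{KiP} proved that their supports are analytic varieties. When the support has positive dimension, this allows the use of differential geometry, as in \cite{LP} and \cite{Nim}. When the support is discrete, analyticity says nothing. Laurain and Petrache \cite[Question 2]{LP} list the classification of discrete uniformly distributed measures as an open problem for every $n\ge2$. The present paper determines their structure.

The obvious examples are the counting measures on orbits of discrete groups of isometries. Kirchheim and Preiss asked whether every example in the plane is homogeneous, and Pham, Tran and Shen \cite{PTS} recently found one that is not. Their example is periodic. We show that periodicity is forced. In Section 3 we find a plane that approximates the support at large scales. In Sections 4 and 5 we show that the support is determined by its intersection with one large ball, and deduce that it is a finite union of orbits.

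The starting point is the method used by Lewis \cite{L}, following \cite{DKT}, to study singular points of asymptotically optimally doubling measures. One expands a radial integral to second order and obtains an approximate quadratic equation for the support, whose coefficients are the first and second moments of the measure. Once the first moment is under control, the second moment identifies a model for the support. We run this argument at infinity, with Gaussian weights as in \cite{KP} and \cite{Pre}. In \cite{L} the first moment is controlled because the point is not flat. Here it is controlled because only finitely many local configurations occur.

Section 4 belongs to the broader study of local rules that force crystalline order, which goes back to \cite{DDSG} and \cite{DLS}. Those papers assume that large neighborhoods of different points are congruent, whereas we know only the distances from the center of each neighborhood. Two ideas in Section 4 are borrowed. The passage from agreement on large balls to agreement on a half-space comes from symbolic dynamics \cite{BL}. The cancellation between nearest points is familiar from the theory of spherical means \cite{AQ}. The new step combines these with recurrence in an induction on dimension.

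Some terminology is needed to state the results. Balls $B(x,r)$ are closed, $\dist(x,\emptyset)=\infty$, and
\[
D(A,B)=\max\Big(\sup_{a\in A}\dist(a,B),\ \sup_{b\in B}\dist(b,A)\Big)
\]
is the Hausdorff distance. A set is \emph{$\delta$-separated} if distinct points are at distance at least $\delta$. It is \emph{relatively dense} if it meets every ball of some fixed radius.

\begin{definition}
Let $\mu$ be a nonzero Radon measure on $\RR^n$.
\begin{enumerate}[(1)]
\item $\mu$ is \emph{uniformly distributed}, with \emph{distribution function} $f$, if $\mu(B(x,r))=f(r)$ for all $x\in\supp\mu$ and $r>0$.
\item Such a measure is \emph{discrete} if it has an atom. Then all points of $\supp\mu$ have the same mass, so $\mu$ is a multiple of the counting measure on a locally finite set.
\item $\mu$ is \emph{homogeneous} if the isometries preserving $\mu$ act transitively on $\supp\mu$.
\end{enumerate}
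\end{definition}

\begin{definition}
Let $\Lambda\subseteq\RR^n$ be nonempty and locally finite, and let $x\in\Lambda$.
\begin{enumerate}[(1)]
\item The \emph{counting function} of $\Lambda$ at $x$ is $N_{\Lambda,x}(r)=\#(\Lambda\cap B(x,r))$, $r\ge0$.
\item The \emph{$r$-patch} of $\Lambda$ at $x$ is the set $\Lambda\cap B(x,r)$, with $x$ marked as its center. Two patches are \emph{congruent} if an isometry of $\RR^n$ takes one onto the other and center to center.
\item $\Lambda$ is a \emph{crystal} if the group of isometries of $\RR^n$ that map $\Lambda$ onto itself has finitely many orbits on $\Lambda$.
\item Let $\cN$ be a finite set of nondecreasing, right continuous, integer valued functions $N$ on $[0,\infty)$ with $N(0)=1$. We call $\Lambda$ an \emph{$\cN$-set} if all its counting functions belong to $\cN$. We call it an \emph{$\cN$-set up to distance $\rho$} if each of its counting functions agrees on $[0,\rho]$ with a member of $\cN$.
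\end{enumerate}
\end{definition}

The following two results describe what was known.

\begin{theorem}[\cite{KiP}]\label{KiP}
Let $\mu$ be uniformly distributed on $\RR^n$. There is an integer $m$, the dimension of $\mu$, such that $\supp\mu$ is an $m$-dimensional real analytic variety and $\mu$ is a multiple of $\cH^m$ restricted to it. If $n=1$, or if $n=2$ and $\supp\mu$ is bounded, then $\mu$ is homogeneous.
\end{theorem}

\begin{theorem}[{\cite[Proposition 1.4]{PTS}}]\label{PTS}
There is a periodic subset of $\ZZ^2$ whose counting measure is uniformly distributed but not homogeneous.
\end{theorem}

Thus one cannot hope for a single orbit. Our first result says that finitely many always suffice.

\begin{theorem}\label{measures}
Let $\mu$ be a discrete uniformly distributed measure on $\RR^n$, let $\Lambda=\supp\mu$, and let $E$ be the affine span of $\Lambda$. There are a finite set $F$, an affine $k$-plane $A\subseteq E$, and a group $\Gamma\cong\ZZ^k$ of isometries of $E$, acting on $A$ as a lattice of translations, such that
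\[
\Lambda=\Gamma F.
\]
All points of $\Lambda$ lie at the same distance from some $k$-plane parallel to $A$. Up to isometry, only finitely many discrete uniformly distributed measures on $\RR^n$ have a given distribution function.
\end{theorem}

If $\Lambda$ is relatively dense, then $k=n$ and $\Lambda$ is a finite union of cosets of a lattice. In general $\Gamma$ need not contain a nontrivial translation, as the set $\{(\cos j,\sin j,j):j\in\ZZ\}$ shows. In the plane we can treat all uniformly distributed measures.

\begin{corollary}\label{plane}
The support of a uniformly distributed measure on $\RR^2$ is one of the following:
\begin{enumerate}[(1)]
\item the plane, a circle, or a family of parallel lines whose cross section is uniformly distributed in $\RR$;
\item a finite set;
\item a locally finite subset of one line or of two parallel lines, invariant under a nonzero translation;
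\item a finite union of cosets of a lattice.
\end{enumerate}
In each case its symmetry group has finitely many orbits.
\end{corollary}

We obtain Theorem \ref{measures} from a characterization of crystals. The closest earlier statement is in terms of patches.

\begin{theorem}[\cite{DLS}]\label{DLS}
Let $\Lambda\subseteq\RR^n$ be relatively dense and $\delta$-separated for some $\delta>0$. If the number of congruence classes of $r$-patches of $\Lambda$ is bounded independently of $r$, then $\Lambda$ is a finite union of cosets of a lattice.
\end{theorem}

The main result of the paper replaces patches by counting functions and drops the assumption of relative density.

\begin{theorem}\label{main}
For every $n$ and every finite family $\cN$ the following hold.
\begin{enumerate}[(1)]
\item Every $\cN$-set in $\RR^n$ is a crystal.
\item Up to isometry there are only finitely many $\cN$-sets in $\RR^n$.
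\item There is $R>0$ such that any two $\cN$-sets which agree on a ball of radius $R$, centered at one of their points, are equal.
\end{enumerate}
In particular, a nonempty locally finite subset of $\RR^n$ is a crystal if and only if it has finitely many distinct counting functions.
\end{theorem}

For relatively dense sets it is enough to count points up to a fixed distance.

\begin{corollary}\label{local}
Given $n$, $\cN$ and $L>0$, there is $\rho>0$ with the following property. If $\Lambda\subseteq\RR^n$ is an $\cN$-set up to distance $\rho$ and meets every ball of radius $L$, then $\Lambda$ is an $\cN$-set and a finite union of cosets of a lattice.
\end{corollary}

These are structure theorems: we do not list the pairs $(\Gamma,F)$ that occur. The proofs use compactness and give no bound on $R$, on $\rho$, or on the number of orbits. It would be interesting to know whether the number of orbits in Theorem \ref{measures} is bounded in terms of $n$. The conclusion fails for measures of dimension two, as an example at the end of Section 5 shows.

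Section 2 collects elementary facts about limits of $\cN$-sets and about pairs of $\cN$-sets. Section 3 contains the moment argument (Theorem \ref{atinfinity}). Section 4 produces, among the limits of translates of any $\cN$-set, one that is determined by a single patch (Theorem \ref{rigid}). Section 5 deduces the results stated above. Two computations are left to the appendix.

\section{The Geometry of Sets with Finitely Many Counting Functions}

Here we record what can be said about $\cN$-sets without using moments. Section 2.1 deals with limits, and Section 2.2 with the way in which two $\cN$-sets can differ.

Fix $\cN$ for Sections 2--4. Let $\cD$ consist of $0$ and the discontinuity points of the members of $\cN$. Each bounded interval contains only finitely many elements of $\cD$. Choose $\delta>0$ with $\cD\cap(0,\delta)=\emptyset$, and choose $r_*>0$ so that distinct members of $\cN$ differ somewhere on $[0,r_*]$. All distances between points of an $\cN$-set lie in $\cD$, so $\cN$-sets are $\delta$-separated.

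\subsection{Behavior under Limits}

For closed sets we write $A_j\to A$ if $\dist(x,A_j)\to\dist(x,A)$ for every $x\in\RR^n$. With this convergence the closed subsets of $\RR^n$, including the empty set, form a compact metrizable space on which translations act continuously. If $A_j\to A$, then each point of $A$ is a limit of points $a_j\in A_j$, and each accumulation point of a sequence $a_j\in A_j$ lies in $A$. A limit of $\delta$-separated sets is $\delta$-separated.

\begin{lemma}\label{patches}
For each $r$, the $r$-patches of $\cN$-sets fall into finitely many congruence classes.
\end{lemma}

\begin{proof}
Such a patch has boundedly many points, and their mutual distances lie in the finite set $\cD\cap[0,2r]$. A distance preserving bijection between two subsets of $\RR^n$ extends to an isometry of $\RR^n$.
\end{proof}

\begin{lemma}\label{limits}
Let $\Lambda_j$ be an $\cN$-set up to distance $\rho_j$, where $\rho_j\to\infty$. Suppose that $\Lambda_j\to\Lambda$ and that $x_j\in\Lambda_j$ converges to $x$. Then, for each $r$ and all large $j$, the $r$-patch of $\Lambda_j$ at $x_j$ is congruent to the $r$-patch of $\Lambda$ at $x$. Moreover, $\Lambda$ is an $\cN$-set. If the $\Lambda_j$ are $\cN$-sets, then $N_{\Lambda,x}=N_{\Lambda_j,x_j}$ for large $j$.
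\end{lemma}

\begin{proof}
For large $j$ the sets $\Lambda_j$ are $\delta$-separated, and hence so is $\Lambda$. Let $p^0=x,p^1,\dots,p^m$ be the points of $\Lambda\cap B(x,r)$. Choose $p^i_j\in\Lambda_j$ with $p^i_j\to p^i$ and $p^0_j=x_j$. The numbers $|p^i_j-p^l_j|$ converge and eventually lie in $\cD$, so they eventually equal $|p^i-p^l|$. For large $j$ the set $\Lambda_j\cap B(x_j,r)$ has no further point, because a sequence of such points would accumulate at some $p^i$, contrary to separation. This proves the congruence.

It follows that $N_{\Lambda,x}$ agrees on each bounded interval with a member of $\cN$. As $\cN$ is finite, $N_{\Lambda,x}\in\cN$. The same argument applies at every point of $\Lambda$. For the last assertion, take $r=r_*$.
\end{proof}

\begin{definition}
The \emph{hull} of an $\cN$-set $\Lambda$, written $\Hull(\Lambda)$, is the closure of $\{\Lambda-x:x\in\Lambda\}$. We say that $\Lambda$ is \emph{uniformly spanning} if there is $R_0$ such that every $R_0$-patch of $\Lambda$ has the same affine span as $\Lambda$.
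\end{definition}

Let $\Lambda'\in\Hull(\Lambda)$. Then $0\in\Lambda'$. Also $\Lambda'-x\in\Hull(\Lambda)$ for every $x\in\Lambda'$, so $\Hull(\Lambda')\subseteq\Hull(\Lambda)$. By Lemma \ref{limits}, every counting function of $\Lambda'$ occurs in $\Lambda$, and so does every patch, up to congruence.

\begin{lemma}\label{spanning}
The hull of every $\cN$-set contains a uniformly spanning set.
\end{lemma}

\begin{proof}
Choose $\Lambda_0$ in the hull whose affine span has the least possible dimension $m$. If $\Lambda_0$ is not uniformly spanning, there are $x_j\in\Lambda_0$ such that the span of $\Lambda_0\cap B(x_j,j)$ has dimension less than $m$. A subsequential limit of $\Lambda_0-x_j$ lies in the hull, and by Lemma \ref{limits} its span has dimension less than $m$. This is a contradiction.
\end{proof}

\subsection{Comparison of Two Sets}

A point well inside the common part of two $\cN$-sets is equally far from the two parts of their symmetric difference.

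\begin{lemma}\label{equidistant}
Let $\Lambda\ne\Lambda'$ be $\cN$-sets which agree on $B(x,r_*)$, where $x\in\Lambda$. Then
\[
\dist(x,\Lambda\setminus\Lambda')=\dist(x,\Lambda'\setminus\Lambda)<\infty.
\]
\end{lemma}

\begin{proof}
By the choice of $r_*$ we have $N_{\Lambda,x}=N_{\Lambda',x}$. After removing the common points, we see that every ball $B(x,r)$ contains as many points of $\Lambda\setminus\Lambda'$ as of $\Lambda'\setminus\Lambda$. At least one of these two sets is nonempty.
\end{proof}

Near the common part, two $\cN$-sets cannot differ by a very small displacement.

\begin{lemma}\label{separation}
For each $r>0$ there is $\eta>0$ with the following property. Let $\Lambda,\Lambda'$ be $\cN$-sets, and let $p\in\Lambda$ and $q\in\Lambda'$ be distinct. If $p$ lies in the affine span of $P=\Lambda\cap\Lambda'\cap B(p,r)$, then $|p-q|\ge\eta$.
\end{lemma}

\begin{proof}
Let $\eta\in(0,1)$ be smaller than the distance between any two distinct elements of $\cD\cap[0,r+1]$. Suppose that $|p-q|<\eta$. For $y\in P$, the numbers $|y-p|$ and $|y-q|$ lie in $\cD\cap[0,r+1]$ and differ by less than $\eta$, so they are equal. Hence $P$ lies in the hyperplane that bisects the segment $[p,q]$. So does the affine span of $P$. This is impossible, since the span contains $p$.
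\end{proof}

The last lemma of this section says that a set contained in a half-space is seen from far away only through its points on the boundary. It is proved in the appendix.

\begin{lemma}\label{layer}
Let $e$ be a unit vector and let $S\subseteq\{z:\langle z,e\rangle\ge0\}$ be locally finite. Suppose that $y_i\in e^\perp$, $y_i\to y$ and $t_i\to\infty$. Then
\[
\dist(y_i-t_ie,S)^2-t_i^2\longrightarrow\dist(y,S\cap e^\perp)^2\quad\text{in }[0,\infty].
\]
\end{lemma}

\section{The Structure at Infinity}

The aim of this section is to show that a uniformly spanning $\cN$-set looks like a plane at large scales. Our standing assumptions are:
\begin{equation}\label{hyp}
\begin{array}{l}
\Lambda\text{ is an $\cN$-set with $0\in\Lambda$ and linear span }E,\\
\text{every $R_0$-patch of $\Lambda$ has affine span }E.
\end{array}
\end{equation}

\begin{theorem}\label{atinfinity}
Assume \eqref{hyp}. There is a linear subspace $V\subseteq E$ with $D(\Lambda,V)<\infty$. If $\Lambda$ has only one counting function, then there is $b\in V^\perp$ such that $\dist(x,b+V)=|b|$ for all $x\in\Lambda$.
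\end{theorem}

Section 3.1 derives an approximate quadratic equation for $\Lambda$ and bounds its linear term. Section 3.2 obtains $V$ from the quadratic term. Throughout, constants $C$ may depend on $\Lambda$, but not on the points or the scales. We write $N_x$ for $N_{\Lambda,x}$.

\subsection{Bounds on the Moments}

For $x\in\Lambda$ and $s>0$, put
\[
I_x(s)=\sum_{z\in\Lambda-x}e^{-s|z|^2}=\int_0^\infty 2sr\,e^{-sr^2}N_x(r)\,dr,
\qquad
\EE_{x,s}[g]=\frac1{I_x(s)}\sum_{z\in\Lambda-x}g(z)e^{-s|z|^2}.
\]
The \emph{first} and \emph{second moments} are
\[
b_{x,s}=\EE_{x,s}[z]\in E,\qquad Q_{x,s}=2s\,\EE_{x,s}[z\otimes z].
\]
We view $Q_{x,s}$ as a positive semidefinite operator on $\RR^n$ and write $Q_{x,s}(y)=\langle Q_{x,s}y,y\rangle$. The function $I_x$ depends only on $N_x$, and so does $\tr Q_{x,s}=-2sI_x'(s)/I_x(s)$.

\begin{lemma}\label{quadric}
Assume \eqref{hyp}. For $x\in\Lambda$, $s>0$ and $0\le k\le3$,
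\begin{equation}\label{tails}
\EE_{x,s}\big[(\sqrt s|z|)^k e^{2\sqrt s|z|}\big]\le C.
\end{equation}
In particular $|b_{x,s}|\le Cs^{-1/2}$ and $\tr Q_{x,s}\le C$. If $y\in\Lambda-x$ and $s|y|^2\le1$, then
\begin{equation}\label{quad}
\Big|2\langle b_{x,s},y\rangle+Q_{x,s}(y)-|y|^2-\frac1s\Big(\frac{I_{x+y}(s)}{I_x(s)}-1\Big)\Big|\le C\sqrt s\,|y|^3.
\end{equation}
\end{lemma}

\begin{proof}
We first show that $N_x(2r)\le CN_x(r)$. Let $M(r)=\max_{x\in\Lambda}N_x(r)$. The set $\Lambda\cap B(x,2r)$ is covered by at most $5^n$ balls of radius $r$ centered in $\Lambda$, so $M(2r)\le5^nM(r)$. Let $c$ be the diameter of a finite subset of $\Lambda$ on which every counting function of $\Lambda$ occurs. Then $M(r)\le N_x(r+c)$ for all $x\in\Lambda$. For $r\ge2c$ this gives
\[
N_x(2r)\le25^nM(r/2)\le25^nN_x(r).
\]
For $r<2c$ we have $N_x(2r)\le M(4c)\le M(4c)N_x(r)$.

A change of variables in the integral for $I_x$ now gives $I_x(s/4)\le CI_x(s)$. That is, $\EE_{x,s}[e^{3s|z|^2/4}]\le C$, which implies \eqref{tails}.

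To prove \eqref{quad}, let $a=\sqrt s|y|\le1$ and $t=2s\langle y,z\rangle$, so that $|t|\le2a\sqrt s|z|$. Expanding the square in $e^{-s|z-y|^2}$ gives
\[
\frac{I_{x+y}(s)}{I_x(s)}=e^{-s|y|^2}\,\EE_{x,s}[e^t].
\]
Since $|e^t-1-t-t^2/2|\le|t|^3e^{|t|}$, it follows from \eqref{tails} that
\[
\EE_{x,s}[e^t]=1+2s\langle b_{x,s},y\rangle+sQ_{x,s}(y)+O(a^3).
\]
The second and third terms on the right are $O(a)$ and $O(a^2)$. Multiply by $e^{-s|y|^2}=1-s|y|^2+O(a^4)$, subtract $1$, and divide by $s$.
\end{proof}

Inequality \eqref{quad} is our counterpart of the quadratic inequality in \cite[Section 4.1]{L}. We use it to improve the bound on the first moment from $Cs^{-1/2}$ to $C$.

\begin{lemma}\label{first}
Assume \eqref{hyp}. There are $s_0>0$ and $C_1$ such that $|b_{x,s}|\le C_1$ for all $x\in\Lambda$ and $0<s\le s_0$.
\end{lemma}

\begin{proof}
We begin with $x=0$. Suppose that $s_j\to0$ and $|b_{0,s_j}|\to\infty$. We may assume that $b_{0,s_j}/|b_{0,s_j}|$ converges to a unit vector $u$. If $y,y'\in\Lambda$ have the same counting function, then $I_y=I_{y'}$. Comparing \eqref{quad} for $y$ and for $y'$ shows that $\langle b_{0,s_j},y-y'\rangle$ is bounded in $j$, and hence $\langle u,y-y'\rangle=0$. Therefore $\langle u,\cdot\rangle$ takes only finitely many values on $\Lambda$. The number $\langle u,b_{0,s_j}\rangle$ is an average of these values, so it is bounded. This contradicts $\langle u,b_{0,s_j}\rangle/|b_{0,s_j}|\to1$.

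Thus $b_{0,s}$ stays bounded as $s\to0$. By \eqref{quad}, $I_y(s)=I_0(s)(1+O(s))$ for each fixed $y\in\Lambda$. There are only finitely many functions $I_y$, so we can find $s_0>0$ with $s_0R_0^2\le1$ and
\[
\Big|\frac{I_{x'}(s)}{I_x(s)}-1\Big|\le Cs\quad\text{for all }x,x'\in\Lambda,\ 0<s\le s_0.
\]
For such $s$, inequality \eqref{quad} gives $|\langle b_{x,s},y\rangle|\le C$ whenever $y\in\Lambda-x$ and $|y|\le R_0$. These vectors $y$ span $E$. By Lemma \ref{patches}, as $x$ varies they form only finitely many configurations up to linear isometries of $E$. Since $b_{x,s}\in E$, the lemma follows.
\end{proof}

\subsection{The Plane at Infinity}

\begin{lemma}\label{second}
Assume \eqref{hyp}. Suppose that $s_j\to0$ and $Q_{0,s_j}\to Q$. Then $Q$ is the orthogonal projection onto a subspace $V\subseteq E$, the function $\dist(\cdot,V)$ is bounded on $\Lambda$, and $\tr Q_{x,s_j}\to\dim V$ for every $x\in\Lambda$.
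\end{lemma}

\begin{proof}
Fix $x\in\Lambda$ and let $t=2s\langle x,z\rangle$. Changing the base point gives
\[
\EE_{x,s}[g]=\frac{\EE_{0,s}[g(z-x)e^t]}{\EE_{0,s}[e^t]}.
\]
By \eqref{tails}, as $s\to0$,
\begin{gather*}
\EE_{0,s}[e^t]=1+O(\sqrt s),\qquad \EE_{0,s}[ze^t]=b_{0,s}+Q_{0,s}x+O(\sqrt s),\\
2s\,\EE_{0,s}[|z-x|^2e^t]=\tr Q_{0,s}+O(\sqrt s),
\end{gather*}
where the implied constants depend on $x$. As $b_{0,s}$ and $Q_{0,s}$ are bounded for small $s$, we obtain
\[
b_{x,s}=b_{0,s}+Q_{0,s}x-x+O(\sqrt s),\qquad \tr Q_{x,s}=\tr Q_{0,s}+O(\sqrt s).
\]
Lemma \ref{first} now shows that $|Qx-x|\le2C_1$ for all $x\in\Lambda$. Hence $\dist(\cdot,V)$ is bounded on $\Lambda$, where $V$ is the kernel of $Q-\mathrm{Id}$. Note that $V\subseteq E$, since the range of $Q$ lies in $E$.

If $v\in V^\perp$, then $\langle v,\cdot\rangle$ is bounded on $\Lambda$. Thus $Q(v)=\lim 2s_j\EE_{0,s_j}[\langle v,z\rangle^2]=0$, and $Qv=0$ because $Q$ is positive semidefinite. So $Q$ is the orthogonal projection onto $V$, and $\tr Q=\dim V$.
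\end{proof}

\begin{proof}[Proof of Theorem \ref{atinfinity}]
Choose $s_j\to0$ so that $Q_{0,s_j}\to Q$ and $b_{0,s_j}\to b$, and let $V$ be given by Lemma \ref{second}. We must show that $\dist(\cdot,\Lambda)$ is bounded on $V$.

Suppose that $v_i\in V$ and $\rho_i=\dist(v_i,\Lambda)\to\infty$. Let $x_i\in\Lambda$ be nearest to $v_i$. After passing to a subsequence, $(x_i-v_i)/\rho_i$ converges to a unit vector $e$, and $\Lambda-x_i\to\Lambda'$. We have $e\in V$ because $\dist(x_i,V)$ is bounded. Every $p\in\Lambda-x_i$ satisfies $|p+x_i-v_i|\ge\rho_i$, so
\begin{equation}\label{half}
\langle z,e\rangle\ge0\quad\text{for all }z\in\Lambda'.
\end{equation}
The set $\Lambda'$ lies in $E$, and $\dist(\cdot,V)$ is bounded on it. By Lemma \ref{limits}, it satisfies \eqref{hyp} with the same $E$ and $R_0$.

We mark the quantities attached to $\Lambda'$ with a prime. By Lemma \ref{second}, $Q'_{0,s_j}$ converges along a subsequence to an orthogonal projection $Q'$. This projection vanishes on $V^\perp$, because $\dist(\cdot,V)$ is bounded on $\Lambda'$. The counting function of $\Lambda'$ at $0$ equals $N_x$ for some $x\in\Lambda$, so $\tr Q'=\lim\tr Q_{x,s_j}=\dim V$. Hence $Q'=Q$, and
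\[
2s_j\,\EE'_{0,s_j}[\langle z,e\rangle^2]\to1
\]
along the subsequence. By \eqref{half}, the Cauchy--Schwarz inequality and \eqref{tails}, for large $j$ in the subsequence,
\[
\langle b'_{0,s_j},e\rangle\ge\frac{\EE'_{0,s_j}[\langle z,e\rangle^2]^2}{\EE'_{0,s_j}[\langle z,e\rangle^3]}\ge\frac1{C\sqrt{s_j}}.
\]
This contradicts Lemma \ref{first} for $\Lambda'$. Therefore $D(\Lambda,V)<\infty$.

Suppose now that $\Lambda$ has only one counting function. Write $x^\perp=x-Qx$. Passing to the limit in \eqref{quad} gives $2\langle b,x\rangle=|x^\perp|^2$ for $x\in\Lambda$. So $\langle b,\cdot\rangle$ is bounded on $\Lambda$, and hence on $V$. Thus $b\in V^\perp$, and the equation becomes $|x^\perp-b|=|b|$.
\end{proof}

\section{Sets Which Agree on a Large Ball}

We call an $\cN$-set $\Lambda$ \emph{rigid}, with radius $R$, if the only $\cN$-set that agrees with $\Lambda$ on a ball $B(x,R)$ with $x\in\Lambda$ is $\Lambda$ itself. Rigidity is preserved by isometries. This section is devoted to the following statement.

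\begin{theorem}\label{rigid}
The hull of every $\cN$-set contains a rigid set.
\end{theorem}

By Lemma \ref{spanning}, it is enough to treat the hull of a set $\Lambda_0$ satisfying \eqref{hyp}. Let $V$ be given by Theorem \ref{atinfinity} and put $K=D(\Lambda_0,V)$. The closure of $\{\Lambda_0+v:v\in V\}$ is compact and invariant under translations by $V$. By Zorn's lemma it contains a minimal nonempty closed invariant subset $\Omega$. By Lemma \ref{limits} and minimality, every $\Lambda\in\Omega$ has the following properties:
\begin{enumerate}
\item[(H1)] $\Lambda$ is an $\cN$-set and $D(\Lambda,V)\le K$;
\item[(H2)] $\Lambda\subseteq E$, and every $R_0$-patch of $\Lambda$ has affine span $E$;
\item[(H3)] the translates $\Lambda+v$, $v\in V$, are dense in $\Omega$.
\end{enumerate}
Also $\Lambda-x\in\Hull(\Lambda_0)$ for $x\in\Lambda\in\Omega$. We shall prove that every member of $\Omega$ is rigid.

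Here is the plan. If rigidity fails, Lemma \ref{equidistant} gives two sets from which a large part of $\Lambda$ is equidistant, and which avoid a large ball. In the limit the ball becomes a half-space, and Lemma \ref{layer} moves the whole configuration to its boundary. Section 4.2 shows that this reduction of dimension can be repeated as long as large empty balls remain. Section 4.1 provides the contradiction when they do not.

\subsection{Recurrence of Projections}

For a linear subspace $W\subseteq V$, let $H_W=W\oplus V^\perp$, and let $\pi_W$ be the orthogonal projection onto $H_W$. In particular $\pi_V$ is the identity.

\begin{definition}
A set $A\subseteq H_W$ is a \emph{$W$-shadow} if, for every finite set $F\subseteq A$ and every $\epsilon>0$, there is $\Lambda\in\Omega$ such that $\dist(p,\pi_W\Lambda)<\epsilon$ for all $p\in F$.
\end{definition}

The following facts are immediate from the definition.
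\begin{itemize}
\item Subsets and closures of $W$-shadows are $W$-shadows, as are their translates by vectors of $W$.
\item If each $A_j$ is a $W$-shadow, so is $\{p:\dist(p,A_j)\to0\}$.
\item If $W'\subseteq W$, then $\pi_{W'}$ maps $W$-shadows to $W'$-shadows.
\item Every point of a $W$-shadow lies within $K$ of $W$, by (H1).
\end{itemize}

\begin{lemma}\label{recurrence}
Let $\Lambda\in\Omega$ and $S\subseteq H_W$. Suppose that $S\cup\pi_W\Lambda$ is a $W$-shadow and that $\dist(\cdot,S)$ is bounded on $W$. Then $\dist(S,\pi_W\Lambda)=0$.
\end{lemma}

\begin{proof}
Fix $\epsilon>0$ and $\rho>\sup_{w\in W}\dist(w,S)$. Call a subset of $H_W$ \emph{spread} if its points have norm less than $\rho$ and mutual distances greater than $\epsilon$. The cardinality of spread sets is bounded. Let $m$ be the largest cardinality of a spread set contained in $\pi_W\Lambda'$ for some $\Lambda'\in\Omega$.

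A small perturbation of a spread set is spread. This has two consequences. First, no $W$-shadow contains a spread set of $m+1$ points. Second, the nonempty family
\[
\cU=\{\Lambda'\in\Omega:\pi_W\Lambda'\text{ contains a spread set of $m$ points}\}
\]
is open in $\Omega$.

By (H3), $\Lambda-v\in\cU$ for some $v\in V$. Let $w=\pi_Wv\in W$, and let $F\subseteq\pi_W\Lambda-w$ be a spread set of $m$ points. Choose $z\in S$ with $|z-w|<\rho$. The set $F\cup\{z-w\}$ lies in the $W$-shadow $(S\cup\pi_W\Lambda)-w$, so it is not a spread set of $m+1$ points. Hence $z-w$ is within $\epsilon$ of $F$, and $\dist(z,\pi_W\Lambda)\le\epsilon$.
\end{proof}

\subsection{Reduction of Dimension}

\begin{definition}\label{triple}
A \emph{bisecting triple over $W$} consists of a set $\Lambda\in\Omega$ and two nonempty $\delta$-separated sets $S^+,S^-\subseteq H_W$ such that
\begin{enumerate}[(i)]
\item $\dist(S^+,S^-)>0$;
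\item $\dist(y,S^+)=\dist(y,S^-)$ for every $y\in\pi_W\Lambda$;
\item $S^+\cup\pi_W\Lambda$ is a $W$-shadow.
\end{enumerate}
\end{definition}

\begin{lemma}\label{descent}
Let $W\subseteq V$, $\Lambda\in\Omega$ and $c,\eta>0$. For each $j$, let $y_j\in\pi_W\Lambda$, and let $S_j^+,S_j^-\subseteq H_W$ be nonempty and $\delta$-separated. Assume that $r_j=\dist(y_j,S_j^+)\to\infty$ and that
\begin{enumerate}[(a)]
\item $|p-q|\ge\eta$ for all $p\in S_j^+\cap B(y_j,r_j+1)$ and $q\in S_j^-$;
\item $\dist(y,S_j^+)=\dist(y,S_j^-)$ for all $y\in\pi_W\Lambda$ with $|y-y_j|\le r_j-c$;
\item $S_j^+\cup\pi_W\Lambda$ is a $W$-shadow.
\end{enumerate}
Then $W\ne\{0\}$, and there is a bisecting triple over a subspace of $W$ of codimension one.
\end{lemma}

\begin{proof}
By (b), we also have $\dist(y_j,S_j^-)=r_j$ for large $j$. Let $z_j\in S_j^+$ be nearest to $y_j$, and let $w_j$ be the orthogonal projection of $z_j$ onto $W$. By (c), both $y_j$ and $z_j$ lie within $K$ of $W$. We may therefore pass to a subsequence along which
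\[
\frac{z_j-y_j}{r_j}\to e\in W,\qquad z_j-w_j\to z\in V^\perp,\qquad \Lambda-w_j\to\bar\Lambda\in\Omega,\qquad S_j^\pm-w_j\to\bar S^\pm .
\]
Here $|e|=1$, so $W\ne\{0\}$. The sets $\bar S^\pm\subseteq H_W$ are $\delta$-separated, $z\in\bar S^+$, and $\bar S^+\cup\pi_W\bar\Lambda$ is a $W$-shadow.

Write $p_j-y_j=(p_j-z_j)+(z_j-y_j)$. Since $\langle z,e\rangle=0$, we see that
\begin{equation}\label{busemann}
\text{if }p_j-w_j\to p,\quad\text{then}\quad|p_j-y_j|-r_j\to\langle p,e\rangle.
\end{equation}
In particular, both $\bar S^+$ and $\bar S^-$ lie in the half-space $\{\langle\cdot,e\rangle\ge0\}$.

Let $x\in\bar\Lambda$ satisfy $\langle x,e\rangle<-c$, and choose $x_j\in\Lambda$ with $x_j-w_j\to x$. Then $\pi_Wx_j-w_j\to\pi_Wx$ and $\langle\pi_Wx,e\rangle<-c$. By \eqref{busemann}, hypothesis (b) applies to $\pi_Wx_j$ for large $j$. In the limit,
\begin{equation}\label{deep}
\dist(\pi_Wx,\bar S^+)=\dist(\pi_Wx,\bar S^-)\quad\text{for }x\in\bar\Lambda,\ \langle x,e\rangle<-c.
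\end{equation}

Now put
\[
W'=W\cap e^\perp,\qquad S^\pm=\bar S^\pm\cap e^\perp\subseteq H_{W'},
\]
and let $\Lambda_1\in\Omega$ be the limit of $\bar\Lambda+t_ie$ along some sequence $t_i\to\infty$. We check that $(\Lambda_1,S^+,S^-)$ is a bisecting triple over $W'$.

The set $S^+$ contains $z$. By \eqref{busemann}, every point of $S^+$ is a limit of points $p_j-w_j$ with $p_j\in S_j^+\cap B(y_j,r_j+1)$ for large $j$. So (a) gives $|p-q|\ge\eta$ for all $p\in S^+$ and $q\in S^-$. This proves (i).

Let $x\in\Lambda_1$, and choose $x_i\in\bar\Lambda$ with $x_i+t_ie\to x$. Then
\[
\pi_Wx_i=\pi_{W'}x_i+\langle x_i,e\rangle e,\qquad \pi_{W'}x_i\to\pi_{W'}x,\qquad\langle x_i,e\rangle\to-\infty.
\]
Apply \eqref{deep} to $x_i$, and apply Lemma \ref{layer} to each of $\bar S^+$ and $\bar S^-$. This yields
\[
\dist(\pi_{W'}x,S^+)=\dist(\pi_{W'}x,S^-).
\]
Thus (ii) holds, and $S^-$ is nonempty.

Finally, the convergence $\pi_{W'}x_i\to\pi_{W'}x$ shows that $S^+\cup\pi_{W'}\Lambda_1$ lies in the closure of $\pi_{W'}(\bar S^+\cup\pi_W\bar\Lambda)$. This proves (iii).
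\end{proof}

\begin{corollary}\label{none}
There is no bisecting triple over any subspace of $V$.
\end{corollary}

\begin{proof}
Suppose otherwise, and choose a bisecting triple $(\Lambda,S^+,S^-)$ over a subspace $W$ of least possible dimension. Let $\eta=\dist(S^+,S^-)$. For $y\in\pi_W\Lambda$, property (ii) and the triangle inequality give $\eta\le2\dist(y,S^+)$. Hence $\dist(S^+,\pi_W\Lambda)>0$.

By Lemma \ref{recurrence}, there are $w_j\in W$ with $\dist(w_j,S^+)\to\infty$. By (H1), there are $y_j\in\pi_W\Lambda$ with $|y_j-w_j|\le K$. Lemma \ref{descent} applies with $S_j^\pm=S^\pm$ and $c=1$. It gives a bisecting triple over a subspace of smaller dimension, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Suppose that some $\Lambda\in\Omega$ is not rigid. Let $\ell=2K+R_0+2$. For each integer $j\ge\max(\ell,r_*)$ there are a point $y_j\in\Lambda$ and an $\cN$-set $\Lambda_j\ne\Lambda$ which agrees with $\Lambda$ on $B(y_j,j)$. Put
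\[
S_j^+=\Lambda\setminus\Lambda_j,\qquad S_j^-=\Lambda_j\setminus\Lambda.
\]
By Lemma \ref{equidistant}, these two sets are at the same finite distance $r_j\ge j$ from $y_j$. So $\Lambda$ and $\Lambda_j$ agree on the open ball of center $y_j$ and radius $r_j$. We verify the hypotheses of Lemma \ref{descent} with $W=V$.

Hypothesis (c) holds because $S_j^+\subseteq\Lambda$. Hypothesis (b) holds with $c=r_*+1$, by Lemma \ref{equidistant}.

For (a), let $p\in S_j^+\cap B(y_j,r_j+1)$. Let $p'$ be the point of the segment $[y_j,p]$ at distance $\ell$ from $p$. By (H1) and convexity, $p'$ lies within $K$ of $V$, and hence within $2K$ of some $x\in\Lambda$. Then
\[
B(x,R_0)\subseteq B(y_j,r_j-1)\cap B(p,2\ell).
\]
So the $R_0$-patch of $\Lambda$ at $x$ is contained in $\Lambda\cap\Lambda_j\cap B(p,2\ell)$. By (H2), its affine span contains $p$. Lemma \ref{separation}, with $r=2\ell$, now gives (a) with $\eta$ independent of $j$.

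Lemma \ref{descent} produces a bisecting triple, contrary to Corollary \ref{none}. Hence every $\Lambda\in\Omega$ is rigid. For $x\in\Lambda$, the set $\Lambda-x$ is a rigid member of $\Hull(\Lambda_0)$.
\end{proof}

\section{Periodicity}

It remains to pass from rigidity to symmetry. The step from a patch that determines the set to a finite number of orbits is the classical one of \cite{DDSG} and \cite{DLS}.

\begin{proof}[Proof of Theorem \ref{main}]
We first show that every $\cN$-set $\Lambda$ is rigid. By Theorem \ref{rigid}, there are $x_j\in\Lambda$ such that $\Lambda-x_j$ converges to a set $\Lambda_1$ which is rigid, say with radius $R_1$. By Lemma \ref{limits}, some isometric copy of $\Lambda$ agrees with $\Lambda_1$ on $B(0,R_1)$. This copy is an $\cN$-set, so it equals $\Lambda_1$. Hence $\Lambda$ is rigid with radius $R_1$.

Suppose that an isometry $g$ takes the $R_1$-patch of $\Lambda$ at $x$ to the $R_1$-patch of $\Lambda$ at $y$. Then $g\Lambda$ agrees with $\Lambda$ on $B(y,R_1)$, so $g\Lambda=\Lambda$. Thus points with congruent $R_1$-patches lie in the same orbit, and (1) follows from Lemma \ref{patches}.

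If (2) failed, there would be a sequence of pairwise nonisometric $\cN$-sets containing $0$. A subsequence would converge to an $\cN$-set $\Lambda$. By Lemma \ref{limits} and the rigidity of $\Lambda$, all but finitely many terms of this subsequence would be isometric to $\Lambda$. This proves (2). For (3), choose a radius of rigidity for each of the finitely many isometry classes, and let $R$ be the largest.

The final assertion follows from (1), since points in the same orbit have the same counting function.
\end{proof}

To describe crystals concretely we use Bieberbach's theorem in the following form.

\begin{theorem}[{see \cite[Section 5.4]{Rat}}]\label{Bieberbach}
Every discrete group of isometries of a Euclidean space has a subgroup $\Gamma\cong\ZZ^k$ of finite index which preserves an affine $k$-plane and acts on it faithfully as a lattice of translations.
\end{theorem}

\begin{lemma}\label{form}
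Let $\Lambda$ be a crystal with affine span $E$. Then $\Lambda=\Gamma F$, where $F$ is finite and $\Gamma\cong\ZZ^k$ is a group of isometries of $E$ acting as a lattice of translations on a $k$-plane $A\subseteq E$. Moreover, $D(\Lambda,A)<\infty$. If $\Lambda$ is relatively dense in $\RR^n$, it is a finite union of cosets of a lattice.
\end{lemma}

\begin{proof}
Let $G$ be the group of isometries of $E$ that preserve $\Lambda$. It has finitely many orbits on $\Lambda$. An element of $G$ close to the identity fixes every point of a given finite spanning subset of $\Lambda$, so $G$ is discrete. Take $\Gamma$ and $A$ from Theorem \ref{Bieberbach}. Since $\Gamma$ has finite index, it also has finitely many orbits on $\Lambda$.

Each $\Gamma$-orbit lies at constant distance from $A$ and projects onto a lattice coset in $A$. So $D(\Lambda,A)<\infty$. If $\Lambda$ is relatively dense, this forces $A=\RR^n$, and then $\Gamma$ is a lattice of translations of $\RR^n$.
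\end{proof}

\begin{proof}[Proof of Theorem \ref{measures}]
The distribution function $f$ determines the mass $f(0+)$ of each atom and the common counting function $N=f/f(0+)$ of $\Lambda$. Apply Theorem \ref{main} with $\cN=\{N\}$. Part (2) gives the finiteness statement. Part (1) and Lemma \ref{form} give $\Gamma$, $F$ and $A$.

A crystal is uniformly spanning, because it has only finitely many orbits. So, after a translation, $\Lambda$ satisfies \eqref{hyp}. By Theorem \ref{atinfinity}, all points of $\Lambda$ lie at the same distance from a plane $b+V$ with $D(\Lambda,V)<\infty$. Since $D(A,V)<\infty$, this plane is a translate of $A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{plane}]
We use Theorem \ref{KiP} and consider each dimension in turn. If $\mu$ has dimension $2$, its support is the plane.

If $\mu$ has dimension $1$, we use the theorem of Laurain and Petrache \cite{LP} that its support is a union of congruent curves of constant curvature, any two of which are at constant positive distance from each other. Two distinct circles of equal radius in the plane are never at constant distance. So the support is a single circle or, in suitable coordinates, $\RR\times X$ with $X\subseteq\RR$ locally finite. In the latter case, the integral $\int e^{-s|x-z|^2}d\mu(z)$ is a multiple of $s^{-1/2}\sum_{t\in X}e^{-s(x_2-t)^2}$, and it is independent of $x\in\supp\mu$. By uniqueness for the Laplace transform, the counting measure on $X$ is uniformly distributed. It is homogeneous by Theorem \ref{KiP}, and hence so is $\mu$.

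If $\mu$ is discrete, its support is a crystal, and Theorem \ref{measures} applies with $k=0$, $1$ or $2$. The cases $k=0$ and $k=2$ give (2) and (4). If $k=1$, the support lies at constant distance from a line, and the square of a generator of $\Gamma$ is a nonzero translation. This gives (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{local}]
Let $R$ be as in Theorem \ref{main}(3), and put $r=R+3L$. If $\rho$ is large enough, then every $r$-patch of an $\cN$-set up to distance $\rho$ is congruent to an $r$-patch of an $\cN$-set. Otherwise we could center a sequence of counterexamples at $0$, pass to a limit, and contradict Lemma \ref{limits}.

Let $\Lambda$ be as in the statement, with this $\rho$. For each $x\in\Lambda$ there is an $\cN$-set $\Lambda_x$ which agrees with $\Lambda$ on $B(x,r)$. If $x,y\in\Lambda$ and $|x-y|\le3L$, then $\Lambda_x$ and $\Lambda_y$ agree on $B(x,R)$, so they are equal. Any two points of $\Lambda$ are joined by a chain in $\Lambda$ with steps of length at most $3L$. Thus $\Lambda_x$ does not depend on $x$. The balls $B(x,r)$, $x\in\Lambda$, cover $\RR^n$, so $\Lambda=\Lambda_x$. Theorem \ref{main}(1) and Lemma \ref{form} complete the proof.
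\end{proof}

\begin{remark}
Discreteness cannot simply be dropped from Theorem \ref{measures}. Slice the cone of Kowalski and Preiss \cite{KP}, which is the model for the singular points in \cite{L}, at the half-integer heights:
\begin{equation}\label{sliced}
\Sigma=\{x\in\RR^4:x_1^2+x_2^2+x_3^2=x_4^2,\ x_4\in\ZZ+\tfrac12\}.
\end{equation}
By Lemma \ref{cone}, the restriction of $\cH^2$ to $\Sigma$ is uniformly distributed. The components of $\Sigma$ are spheres of unbounded radii. Hence its symmetry group has infinitely many orbits.
\end{remark}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma \ref{layer}]
For $z\in S$ we have
\[
|y_i-t_ie-z|^2-t_i^2=|y_i-z|^2+2t_i\langle z,e\rangle.
\]
Let $m_i$ be the infimum of this quantity over $z\in S$. Testing with $z\in S\cap e^\perp$ gives $\limsup m_i\le\dist(y,S\cap e^\perp)^2$.

Conversely, suppose that $m_i$ has a finite limit along a subsequence, and let $z_i\in S$ attain the infimum. For large $i$ both terms on the right are nonnegative, so the $z_i$ are bounded. As $S$ is locally finite, $z_i$ equals a fixed point $z$ along a further subsequence. Since $t_i\to\infty$, we must have $\langle z,e\rangle=0$. The limit is therefore $|y-z|^2\ge\dist(y,S\cap e^\perp)^2$.
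\end{proof}

The next computation rests on Archimedes' formula for the area of a spherical cap. Its role for the cone itself was pointed out by Nimer \cite{Nim}.

\begin{lemma}\label{cone}
The restriction of $\cH^2$ to the set $\Sigma$ in \eqref{sliced} is uniformly distributed.
\end{lemma}

\begin{proof}
Let $x\in\Sigma$ and $a=x_4$. The slice $\Sigma_t$ at height $t$ is a $2$-sphere of radius $|t|$. For $z\in\Sigma_t$,
\[
|x-z|^2=2a^2+2t^2-2at-2|at|u,
\]
where $u$ is the cosine of the angle between $(x_1,x_2,x_3)$ and $(z_1,z_2,z_3)$. The image of the area measure of $\Sigma_t$ under $u$ is $2\pi t^2\,du$ on $[-1,1]$. Hence
\[
\int_{\Sigma_t}e^{-s|x-z|^2}\,d\cH^2(z)=\frac{\pi t}{sa}\Big(e^{-2s(t-a)^2}-e^{-2s(t^2+a^2)}\Big).
\]
We sum over $t\in\ZZ+\frac12$. The second term is odd in $t$ and contributes nothing. In the first term we put $t=a+k$ and obtain
\[
\int_\Sigma e^{-s|x-z|^2}\,d\cH^2(z)=\frac{\pi}{sa}\sum_{k\in\ZZ}(a+k)e^{-2sk^2}=\frac\pi s\sum_{k\in\ZZ}e^{-2sk^2}.
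\]
This does not depend on $x$. By uniqueness for the Laplace transform, neither does $\cH^2(\Sigma\cap B(x,r))$.
\end{proof}

\end{document}
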